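\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\ep}{\varepsilon}
\newcommand{\ly}{\langle y\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}

\title{Compactness of solutions to the CR Yamabe problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a strictly pseudoconvex CR manifold of dimension at least $5$, we prove that solutions of the CR Yamabe equation and of its subcritical approximations can blow up only at zeros of the Chern tensor. No bound on the energy is assumed. On a closed manifold the set of solutions is therefore compact if the Chern tensor has no zeros, which is the generic situation for real hypersurfaces of dimension at least $7$. We also prove compactness on all closed spherical CR manifolds of dimension at least $7$ other than the sphere.
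\end{abstract}

\section{Introduction}

Let $(M^{2n+1},\theta)$ be a closed, connected, smooth, strictly pseudoconvex CR manifold with a contact form $\theta$. The CR Yamabe problem asks for a conformal contact form of constant Webster curvature. It was solved by Jerison and Lee \cite{JL1,JL2,JL3}, Gamara \cite{G}, and Gamara and Yacoub \cite{GY}.

Let $L_\theta$ be the CR invariant sub-Laplacian, normalized as in Section 2.1. Put $p=1+\frac2n$, fix $q_0\in(1,p)$, and consider
\begin{equation}\label{Y}
L_\theta u=u^q,\qquad u>0,\qquad q_0\le q\le p .
\end{equation}
On a closed manifold there are solutions only if the first eigenvalue of $L_\theta$ is positive, and we assume this. Let $\mathcal M_q$ be the set of solutions. The CR form of Schoen's compactness problem is to decide when
\begin{equation}\label{compact}
\|u\|_{C^m(M)}+\|1/u\|_{C^0(M)}\le C(M,\theta,q_0,m)
\qquad\forall\ u\in\mathcal M_q,\ q_0\le q\le p,\ m\ge0 .
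\end{equation}

In Riemannian geometry, Schoen \cite{S} proved such a bound on locally conformally flat manifolds other than the sphere. For general manifolds it was established, in increasing dimensions, by Li and Zhu \cite{LZhu}, Druet \cite{D}, Marques \cite{M}, Li and Zhang \cite{LZ2,LZ3}, and Khuri, Marques and Schoen \cite{KMS}, who reached dimension $24$ given the positive mass theorem. It fails from dimension $25$ on \cite{B,BM}. By \cite{LZ2,M} it holds in all dimensions $\ge6$ if the Weyl tensor has no zeros.

Much less is known about (\ref{compact}). Afeltra \cite{A} proved compactness in dimension $3$, and Afeltra, Pinamonti and Ho \cite{APH} proved it in dimension $5$. Both theorems assume that the mass is positive at every point. Afeltra and Pinamonti \cite{AP} gave a non-compact example in dimension $3$. To our knowledge, no a priori estimate was known in dimensions $\ge7$, except where all solutions can be classified.

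Our approach comes from Li and Zhang \cite{LZ3}. They add to the standard bubble a correction which solves the linearized equation, and they show that its interaction with the curvature has a favorable sign in the Pohozaev identity. The following formal computation shows how this idea enters in the CR case. Let $n\ge2$, and let $S$ be the Chern tensor. A zero of $S$ is called an umbilic point, and $M$ is spherical if and only if $S\equiv0$ \cite{CM}. At a blow up point of scale $\ep$, the rescaled solution should have the profile
\[
v=U+\ep^2v^{(2)}+\cdots,\qquad \cL v^{(2)}=-F .
\]
Here $U$ is the Jerison--Lee bubble, $\cL$ is the linearized operator at $U$, and $F$ is linear in the curvature. Unlike the Weyl tensor, $S$ defines a nonzero scalar polynomial $S_{\alpha\bar\beta\gamma\bar\delta}z^\alpha\bar z^\beta z^\gamma\bar z^\delta$, so no symmetry forces $F$ to vanish. The correction thus enters the Pohozaev identity at the same order $\ep^4$ as $|S|^2$, through the term
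\[
2\ep^4\int Fv^{(2)}=-2\ep^4\int v^{(2)}\cL v^{(2)} .
\]
We bound this term from above by the second variation of the sharp Sobolev inequality. What remains is exactly the negative quantity computed in \cite{JL3}.

\begin{thm}\label{thm0}
Let $(M^{2n+1},\theta)$ be a closed, connected, strictly pseudoconvex CR manifold. Then {\rm(\ref{compact})} holds in each of the following cases:

{\rm(i)} $n\ge2$, and $M$ has no umbilic points;

{\rm(ii)} $n\ge3$, and $M$ is spherical and not CR equivalent to $\mathbb S^{2n+1}$.
\end{thm}

For example, the theorem covers every closed locally homogeneous strictly pseudoconvex CR manifold of dimension $\ge7$ except the sphere. It has the following consequences.

\begin{cor}\label{cor1}
Let $X$ be a complex manifold of complex dimension $n+1\ge4$. Then {\rm(\ref{compact})} holds for a $C^\infty$ open and dense set of closed strictly pseudoconvex hypersurfaces of $X$.
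\end{cor}

\begin{cor}\label{cor2}
Under the hypotheses of Theorem \ref{thm0}, the total Leray--Schauder degree of the positive solutions of $u-L_\theta^{-1}u^p=0$ is $-1$. In particular, if all solutions are nondegenerate, their number is finite and odd.
\end{cor}

\begin{rem}\rm
We do not settle (\ref{compact}) when $S$ vanishes somewhere but not identically. In view of \cite{B,BM}, one should not expect compactness for all such manifolds in high dimensions.
\end{rem}

Part (i) of Theorem \ref{thm0} follows from a local estimate, which requires no condition at the boundary of the domain.

\begin{thm}\label{thm1}
Let $(M^{2n+1},\theta)$, $n\ge2$, be a strictly pseudoconvex CR manifold, not necessarily closed. Let $\mathcal K\subset M$ be a compact set without umbilic points. Then every solution of {\rm(\ref{Y})} on $M$ satisfies
\[
\max_{\mathcal K}u\le C(M,\theta,\mathcal K,q_0).
\]
\end{thm}

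The method of moving spheres, which gives the first upper bound in \cite{LZ3}, is not available here. We replace it by a continuity argument in the radius, as in \cite{D}, and by the exclusion of clusters, as in \cite{S,LZhu}. This requires a classification of certain entire solutions on the Heisenberg group. For $n\ge3$ the classifications in \cite{JL2,CLMR,FV} assume integrability or decay, which our limits need not have. We therefore prove the statement that we need, Proposition \ref{entire}. It serves as a tool, and we claim no priority for it.

Section 2 contains the proof of Theorem \ref{thm1}, and Section 3 the proofs of Theorem \ref{thm0} and its corollaries. The curvature expansion and the facts on entire solutions are established in the appendices. From now on $n\ge2$.

\section{The proof of Theorem \ref{thm1}}

In the first three subsections we study an isolated blow up point. In the last two we show that every blow up is of this kind and complete the proof.

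\subsection{The set up}

On $\Hn=\mathbb C^n\times\mathbb R$, with points $y=(z,t)$ and homogeneous dimension $Q=2n+2$, let
\[
Z_\alpha=\partial_{z^\alpha}+i\bar z^\alpha\partial_t,\qquad
L_0=-\frac1{2n^2}\sum_\alpha(Z_\alpha\bar Z_\alpha+\bar Z_\alpha Z_\alpha),\qquad
\delta_\lambda(z,t)=(\lambda z,\lambda^2t).
\]
We normalize $L_\theta$ by a dimensional constant so that it equals $L_0$ for the standard contact form. Put
\[
\omega=t+i|z|^2,\quad \rho=|\omega|^{1/2},\quad \ly=1+\rho,\quad \Omega_r=\{\rho<r\},\quad
U=|\omega+i|^{-n},\quad \Gamma=\rho^{-2n}.
\]
Then $L_0U=U^p$, and $L_0\Gamma$ is $\kappa$ times the Dirac mass at $0$, with $\kappa>0$. The \emph{bubbles} are the left translates of the functions $\lambda^nU\circ\delta_\lambda$.

Let $\cL=L_0-pU^{p-1}$ and $I=\int U^{p+1}$. By \cite{JL2}, $U$ is an extremal for the Sobolev inequality, so $\cL\ge0$ on $\{\int U^p\psi=0\}$. Since $\cL U=-(p-1)U^p$, it follows that
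\begin{equation}\label{spec}
\int\psi\,\cL\psi\ \ge\ -\frac{p-1}I\Big(\int U^p\psi\Big)^2\qquad\forall\ \psi\in C_c^\infty(\Hn).
\end{equation}
By Malchiodi and Uguzzoni \cite{MU}, every finite energy solution of $\cL\psi=0$ is tangent to the family of bubbles. As $U$ has a nondegenerate maximum at $0$, such a solution satisfies
\begin{equation}\label{nondeg}
\psi(0)=0,\ d\psi(0)=0\quad\Longrightarrow\quad\psi\equiv0 .
\end{equation}

We work near a point $x_\infty\in M$ in one of two cases:
\[
\mbox{(N)}\ \ S(x_\infty)\ne0;\qquad\qquad\mbox{(F)}\ \ M\mbox{ is spherical near }x_\infty .
\]
To each $x$ near $x_\infty$ we attach a contact form $\theta_x=\phi_x^{2/n}\theta$, with $\phi_x(x)=1$ and $d\phi_x(x)=0$, and coordinates $(z,t)$ centered at $x$.

In case (N) we take the normalized contact form and the normal coordinates of \cite[Sections 2 and 3]{JL3}. The one-jet of $\phi_x$ may be prescribed in that construction. In case (F) we take a CR chart in which $\theta_x$ is the standard form, adjusting the one-jet by an automorphism of the sphere. On $\Hn$ itself we use left translations.

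These data can be chosen bounded in $C^\infty$, uniformly in $x$, on $\Omega_{4r_0}$ for some small $r_0$. We write $d$ for the Carnot--Carath\'eodory distance and $B(x,r)$ for its balls. In the chart at $x$, $d(x,\cdot)$ is comparable to $\rho$. After dilation by a factor tending to infinity, $d$ converges locally uniformly to the distance of $\Hn$.

Let $u$ solve (\ref{Y}), and put $\tau=p-q$. Its \emph{rescaling with center $x$ and scale $\ep$} is
\[
v=\ep^{\frac2{q-1}}\,(u/\phi_x)\circ\delta_\ep .
\]
Let $X_1,\dots,X_{2n}$ be the real and imaginary parts of the $Z_\alpha$, and let $X_0=\partial_t$. Their weights are $o(j)=1$ for $j\ge1$ and $o(0)=2$. After multiplication by the volume density $a$ of $\theta_x$, the equation becomes
\begin{equation}\label{eqv}
L_\ep v:=-X_j(A^{jl}_\ep X_lv)+c_\ep v=a_\ep\mu_\ep v^q,
\end{equation}
where, for smooth functions $A^{jl}$ and $c$,
\[
A_\ep^{jl}=\ep^{2-o(j)-o(l)}A^{jl}\circ\delta_\ep,\quad c_\ep=\ep^2c\circ\delta_\ep,\quad
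a_\ep=a\circ\delta_\ep,\quad \mu_\ep=\phi_x^{-\tau}\circ\delta_\ep .
\]
We write $f=O_*(m)$ if, for every $j\ge0$, the left invariant horizontal derivatives of $f$ of order $j$ are bounded by $C_j\ly^{-j}m$. In normal coordinates the frame differs from the flat one by terms of relative weight at least two \cite[Proposition 2.5]{JL3}. Hence, for $\ep\rho\le 2r_0$,
\begin{equation}\label{coef}
A_\ep^{jl}-A_0^{jl}=O_*(\ep^2\ly^{o(j)+o(l)}),\quad c_\ep=O_*(\ep^2),\quad
a_\ep-1=O_*(\ep^2\ly^2),\quad \mu_\ep-1=O_*(\tau).
\end{equation}
In case (F), $L_\ep=L_0$ and $a_\ep=1$.

The critical energy density is
\[
e_\ep(v)=\tfrac12A_\ep^{jl}X_jvX_lv+\tfrac12c_\ep v^2-\tfrac{a_\ep}{p+1}v^{p+1}.
\]
For $v=O_*(\ly^{-2n})$, Taylor expansion of the coefficients gives
\begin{equation}\label{taylor}
e_\ep(v)=e_0(v)+\sum_{m=2}^4\ep^me^{(m)}(v)+O(\ep^5\ly^{3-4n}),\qquad e^{(m)}(v)=O(\ly^{m-2-4n}),
\end{equation}
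and $\ep\partial_\ep$ may be applied term by term. Let $F$ be the Euler--Lagrange expression of $e^{(2)}$ at $U$. Then
\[
L_\ep U-a_\ep U^p=\ep^2F+O_*(\ep^3\ly^{1-2n}),\qquad F=O_*(\ly^{-2n}).
\]
We put $\beta=\int FU$.

Fix a smooth function $\zeta_1$, supported in $\Omega_1$ and equal to $1$ on $\Omega_{1/2}$, and let $\zeta_T=\zeta_1\circ\delta_{1/T}$. Let $\ell(T)=1$ if $n\ge3$, and $\ell(T)=\log T$ if $n=2$. The next lemma is proved in Appendix A.

\begin{lem}\label{JL}
In case {\rm(N)} we have $\int e^{(2)}(U)=\int e^{(3)}(U)=0$. Moreover there is $\gamma_n>0$ such that, as $T\to\infty$ and uniformly in $x$,
\[
\int\zeta_T^2\,e^{(4)}(U)+\frac{\beta^2}{2(p-1)I}=\big(-\gamma_n|S(x)|^2+o(1)\big)\,\ell(T).
\]
\end{lem}

The natural length attached to a solution is $\ep_u=u^{-(q-1)/2}$. If $\ep_u\ge r/C_0$ on a small ball $B(x,r)$, then $u$ solves there a linear equation with potential $O(r^{-2})$. The Harnack inequality and the subelliptic estimates \cite{FS,JL1} give
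\begin{equation}\label{harnack}
C^{-1}u(x)\le u\le Cu(x),\qquad |\nabla_b^ju|\le C_jr^{-j}u(x)\qquad\mbox{on }B(x,r/2).
\end{equation}
The constants are uniform, because the dilated structures form a precompact family.

Now let $u_k$ be solutions with $q_k\to p$, and let $x_k\to x_\infty$. Let $0<r_k\le r_0$, with $r_k\to0$ in case (N). Put $\ep_k=\ep_{u_k}(x_k)$ and $R_k=r_k/\ep_k$. Let $v_k$ be the rescaling with center $x_k$ and scale $\ep_k$, so that $v_k(0)=1$. We call $x_k$ an \emph{isolated blow up of radius $r_k$} if
\begin{equation}\label{iso}
R_k\to\infty,\qquad dv_k(0)=0,\qquad v_k^{q_k-1}\le C\ly^{-2}\quad\mbox{in }\Omega_{2R_k}.
\end{equation}
By (\ref{harnack}) and Lemma \ref{decay} in Appendix B, $v_k$ then converges in $C^\infty_{loc}$ to a bubble, and the normalization shows that this bubble is $U$. We pass to subsequences freely and often omit the index $k$.

\begin{prop}\label{main}
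Let $x_k$ be an isolated blow up of radius $r_k$. Then, along a subsequence:

{\rm(a)} $v_k\le CU$ in $\Omega_{R_k}$;

{\rm(b)} $R_k^{2n}v_k\circ\delta_{R_k}\to\Gamma+b$ in $C^\infty_{loc}(\Omega_1\setminus\{0\})$, where $L_0b=0$ in $\Omega_1$ and $b(0)\le0$;

{\rm(c)} in case {\rm(N)}, $\ep_k^4\,\ell(R_k)\le CR_k^{-2n}$.
\end{prop}

We first derive (b) and (c) from (a), and then prove (a). Note that (a) and (\ref{harnack}) give $v=O_*(\ly^{-2n})$ in $\Omega_R$.

\subsection{Estimate of $v_k-U$}

We begin with a Pohozaev identity. Let $\mathcal Z$ be the generator of the dilations, and put $\dot v=\mathcal Zv+nv$. Let $\hat e_\ep$ be $e_\ep$ with its last term replaced by $-a_\ep\mu_\ep v^{q+1}/(q+1)$. Fix $\eta\in(0,\frac12]$, and put $\zeta=\zeta_{\eta R}$ and $\chi=\zeta^2$.

In the integral $\int(\chi\circ\delta_\lambda)\,\hat e_{\lambda\ep}(\lambda^nv\circ\delta_\lambda)$, the quadratic part is independent of $\lambda$, and the last term is proportional to $\lambda^{-n\tau}$. We differentiate at $\lambda=1$ and test (\ref{eqv}) with $\chi\dot v$. This gives
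\[
\cP:=\int\Big[\dot v\,A_\ep^{jl}X_jvX_l\chi-(\mathcal Z\chi)\,\hat e_\ep(v)\Big]
=\int\chi\,\ep\partial_\ep\hat e_\ep(v)-\frac{n\tau}{q+1}\int\chi a_\ep\mu_\ep v^{q+1}.
\]
By (a), $\ep\partial_\ep(\hat e_\ep-e_\ep)(v)=O(\tau\ep\ly^{-4n-2})$. Since $v\to U$, we obtain
\begin{equation}\label{poho}
\cP=\int\chi\,\ep\partial_\ep e_\ep(v)-\Big(\frac{nI}{p+1}+o(1)\Big)\tau .
\end{equation}
For fixed $\eta$ we have $\cP=O(R^{-2n})$, while the integral in (\ref{poho}) is $O(\ep^2)$. Thus
\begin{equation}\label{tau}
\tau\le C(\ep^2+R^{-2n}).
\end{equation}

The next estimate is modeled on \cite{CL,M,LZ3}.

\begin{lem}\label{west}
Assume {\rm(a)}. Put $w=v-U$ and $m=\ep^2\ly^{2-2n}+R^{-2n}$. Then $|w|\le Cm$ in $\Omega_R$, and $w=O_*(m)$ in $\Omega_{R/2}$.
\end{lem}

\noindent{\bf Proof.} By (\ref{eqv}), (\ref{coef}) and (\ref{tau}), for $k$ large,
\begin{equation}\label{eqw}
(L_\ep-V)w=O_*\big((\ep^2+R^{-2n})\ly^{-2n}\big),\qquad V=O_*(\ly^{-7/2}),
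\end{equation}
where $V=qa_\ep\mu_\ep\int_0^1(U+sw)^{q-1}ds$.

For $0<j<2n$ let $\Psi_j=\kappa^{-1}\rho^{-j-2}*\Gamma$. This function is positive, smooth away from $0$, and homogeneous of degree $-j$, and $L_0\Psi_j=\rho^{-j-2}$. Since $L_0|z|^2=-1/n$, we can fix $C_1$ and then decrease $r_0$ so that $\Psi_0:=1-C_1\ep^2|z|^2$ satisfies $\frac12\le\Psi_0\le1$ and $L_\ep\Psi_0\ge0$ in $\Omega_R$. By (\ref{coef}), if $r_0$ is small and $\rho_0$ is large, then for $\rho_0\le\rho\le R$
\[
(L_\ep-V)\Psi_{2n-2}\ge\tfrac12\rho^{-2n},\qquad (L_\ep-V)(\Psi_0+\Psi_1)>0 .
\]
The choice of $r_0$ does not depend on the constant in (a). These positive strict supersolutions give the maximum principle in this region. We have $|w|\le CR^{-2n}$ for $\rho=R$. Hence, with $M_k=\max_{\rho\le\rho_0}|w|$,
\begin{equation}\label{barrier}
|w|\le C(M_k+\ep^2)\ly^{2-2n}+CR^{-2n}\qquad\mbox{in }\Omega_R .
\end{equation}

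Suppose that $M_k/(\ep^2+R^{-2n})\to\infty$. Then $w/M_k$ converges to a solution $\psi\not\equiv0$ of $\cL\psi=0$, with $\psi=O(\ly^{2-2n})$, $\psi(0)=0$ and $d\psi(0)=0$. The representation $\psi=\kappa^{-1}(pU^{p-1}\psi)*\Gamma$ improves the decay to $O(\ly^{-2n}\log(2+\rho))$, so $\psi$ has finite energy. This contradicts (\ref{nondeg}).

Thus $M_k\le C(\ep^2+R^{-2n})$, and (\ref{barrier}) gives $|w|\le Cm$. The bounds on the derivatives follow from (\ref{eqw}). $\Box$

\subsection{The sign in the Pohozaev identity and proof of Proposition \ref{main}}

Put $N=\ep^4\ell(R)+R^{-2n}+\tau$. In this subsection $o(\cdot)$ refers to $k\to\infty$ with $\eta$ fixed.

\begin{lem}\label{sign}
Assume {\rm(a)}. In case {\rm(N)} there is a constant $C$, independent of $\eta$, such that
\[
\int\chi\,\ep\partial_\ep e_\ep(v)\le-4\gamma_n|S(x_k)|^2\ep^4\ell(R)+C\eta^{2n}R^{-2n}+o(N).
\]
\end{lem}

\noindent{\bf Proof.} In $\Omega_R$ we have $\ep\ly\le C$ and $m\le C\ly^{-2n}$. Since $\ep R=r\to0$,
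\begin{align}
\int_{\Omega_R}\big(\ep^2m^2+\ep^3\ly^{1-2n}m+\ep^5\ly^{3-4n}\big)
&\le C\int_{\Omega_R}\big(\ep^5\ly^{3-4n}+\ep^2R^{-2n}\ly^{-2n}\big)\nonumber\\
&=o(\ep^4)+O(r^2R^{-2n})=o(N).\label{err}
\end{align}

We insert $v=U+w$ in (\ref{taylor}), and expand $e^{(2)}$ to first order in $w$ and $e^{(3)},e^{(4)}$ to order zero. By Lemma \ref{west}, the remainders are bounded by the integrand in (\ref{err}). We integrate by parts in the linear term. The terms containing a derivative of $\chi$ are $O(\ep^2R^{2-2n})=o(N)$. For $j=2,3$, Lemma \ref{JL} gives
\[
\ep^j\int\chi e^{(j)}(U)=-\ep^j\int(1-\chi)e^{(j)}(U)=O(r^jR^{-2n})=o(N).
\]
Therefore
\begin{equation}\label{s1}
\int\chi\,\ep\partial_\ep e_\ep(v)=4\ep^4\int\chi e^{(4)}(U)+2\ep^2\int\chi Fw+o(N).
\end{equation}

The second term on the right is the contribution of the correction. To estimate it, write (\ref{eqv}) as
\begin{equation}\label{lin}
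\cL w=-\ep^2F+\mathcal R,\qquad
|\mathcal R|\le C\big(\ep^3\ly^{1-2n}+\ep^2m+\ly^{2n-4}m^2+\tau\ly^{-2n-3}\big).
\end{equation}
By (\ref{err}) and $\int_{\Omega_R}\ly^{2n-4}m^3=O(\ep^6\ell(R)+R^{-2n-2})$, we have $\int_{\Omega_R}m|\mathcal R|=o(N)$. Testing (\ref{lin}) with $\zeta^2w$ gives
\begin{equation}\label{s2}
\ep^2\int\chi Fw=-\int(\zeta w)\,\cL(\zeta w)+\int w^2A_0^{jl}X_j\zeta X_l\zeta+o(N).
\end{equation}
The last integral is at most
\[
C\ep^4(\eta R)^{4-2n}+C\eta^{2n}R^{-2n}=C\eta^{2n}R^{-2n}+o(N).
\]

Next we test (\ref{lin}) with $\zeta U$ and use $\cL U=-(p-1)U^p$. Both $\int_{\Omega_R}U|\mathcal R|$ and the terms containing derivatives of $\zeta$ are $o(\ep^2)+O(R^{-2n}+\tau)$. Hence
\[
(p-1)\int U^p\zeta w=\ep^2\beta+o(\ep^2)+O(R^{-2n}+\tau).
\]
The square of the right side is $\ep^4\beta^2+o(N)$. Applying (\ref{spec}) to $\zeta w$ in (\ref{s2}), we find
\[
\ep^2\int\chi Fw\le\frac{\ep^4\beta^2}{(p-1)I}+C\eta^{2n}R^{-2n}+o(N).
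\]
The lemma follows from this, (\ref{s1}) and Lemma \ref{JL}. $\Box$

\medskip

\noindent{\bf Proof of Proposition \ref{main}.} Assume (a) for the moment. Then $R^{2n}v\circ\delta_R$ converges in $C^\infty_{loc}(\Omega_1\setminus\{0\})$ to a solution $h$ of $L_0h=0$. By Lemma \ref{west}, $b=h-\Gamma=O(\rho^{2-2n})=o(\Gamma)$ at $0$, so the singularity of $b$ is removable. By scaling,
\[
R^{2n}\cP\to\cP_0(h):=\int\Big[\dot h\,A_0^{jl}X_jhX_l\zeta_\eta^2-\tfrac12(\mathcal Z\zeta_\eta^2)A_0^{jl}X_jhX_lh\Big].
\]
The Pohozaev identity for $L_0h=0$, applied with the difference of two cut-off functions, shows that $\cP_0(h)$ does not depend on $\eta$. By homogeneity, $\cP_0(\Gamma)=0$. Replacing $b$ by the constant $b(0)$ changes $\cP_0(h)$ by $O(\eta)$. Letting $\eta\to0$, we get
\[
\cP_0(h)=nb(0)\int A_0^{jl}X_j\Gamma\,X_l\zeta_\eta^2=n\kappa\,b(0).
\]

In case (F) the integral in (\ref{poho}) vanishes, and so $b(0)\le0$. In case (N), (\ref{poho}) and Lemma \ref{sign} give, for $k$ large,
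\[
\big(n\kappa\,b(0)-C\eta^{2n}+o(1)\big)R^{-2n}+2\gamma_n|S(x_\infty)|^2\ep^4\ell(R)\le0 .
\]
This proves (c). Since $\eta$ is arbitrary, it also proves $b(0)\le0$.

It remains to prove (a). Let $R_k'$ be the largest number in $(0,R_k]$ such that $v_k\le2U$ in $\Omega_{R_k'}$. Then $R_k'\to\infty$. If $R_k'\ge cR_k$ for some $c>0$, then (a) follows from (\ref{iso}) and (\ref{harnack}).

Suppose that $R_k'/R_k\to0$. Then $x_k$ is an isolated blow up of radius $\ep_kR_k'$ which satisfies (a), so (b) holds for this radius. By (\ref{harnack}), the convergence in (b) now holds on all of $\Hn\setminus\{0\}$. Thus $b$ is an entire solution of $L_0b=0$ which is bounded below, and it is constant by the Harnack inequality. By the maximality of $R_k'$, we have $\Gamma+b=2\Gamma$ at some point with $\rho=1$. So $b=1$, which contradicts $b(0)\le0$. $\Box$

\subsection{Exclusion of clusters}

For $q=p$ we have $\ep_U=|\omega+i|\ge\rho$. Hence we can fix $K=K(n)$ such that every bubble $u$ satisfies
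\begin{equation}\label{K}
d(P,P')<K\max\{\ep_u(P),\ep_u(P')\}\qquad\forall\ P,P'.
\end{equation}
For any solution $u$, we call $(P,P')$ a \emph{pair} if
\[
d(P,P')>K\max\{\ep_u(P),\ep_u(P')\},
\]
and we call $d(P,P')$ its \emph{length}. We use two elementary observations.

First, suppose that the closed ball $\bar B(P_k,s_k)$ contains no pair for $u_k$, and that $\ep_{u_k}(P_k)=o(s_k)$. Let $x_k$ maximize $u_k$ on this ball. Then
\begin{equation}\label{peak}
\ep_{u_k}\ge\max\{\ep_{u_k}(x_k),\ d(x_k,\cdot)/K\}\qquad\mbox{on }\bar B(P_k,s_k).
\end{equation}
In particular $d(x_k,P_k)=o(s_k)$, and $x_k$ is an interior maximum. So (\ref{iso}) holds whenever $\ep_k\ll r_k\le c_0s_k$, where $c_0>0$ is a fixed small constant. We call $x_k$ the \emph{peak} near $P_k$.

Second, let $(P,P')$ be a pair of length $s$, let $\Lambda\ge2$, and let $u$ be defined on the compact ball $\bar B(P,2\Lambda s)$. Then there is a pair $(\hat P,\hat P')$, of length $\hat s\le s$, such that
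\begin{equation}\label{pick}
B(\hat P,\Lambda\hat s)\subset B(P,2\Lambda s),\qquad B(\hat P,\Lambda\hat s)\mbox{ contains no pair of length less than }\hat s/2 .
\end{equation}
Indeed, as long as the second condition fails, we pass to a pair which violates it. The lengths are at least halved at each step, so all the balls remain in $B(P,2\Lambda s)$. The process stops because $u$ is bounded there.

\begin{lem}\label{cluster}
Let $q_k\to p$. Let $(P_k,P_k')$ be pairs for $u_k$, of lengths $s_k\to0$, with $P_k\to x_\infty$. Suppose that $\Lambda_k\to\infty$, and that $u_k$ is defined in $B(P_k,\Lambda_ks_k)$ and has no pair of length less than $s_k/2$ there. Then, along a subsequence, the rescalings with center $P_k$ and scale $s_k$ converge in $C^\infty_{loc}$ to a positive solution of $L_0v=v^p$ on $\Hn$. This solution has no pair of length less than $1/2$, and it is not a bubble.
\end{lem}

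\noindent{\bf Proof.} It suffices to show that the rescalings are locally bounded. Indeed, they then converge by (\ref{harnack}). The absence of short pairs passes to the limit, and the limit of $(P_k,P_k')$ violates (\ref{K}).

Suppose that they are not locally bounded. Closed balls of radius $s_k/5$ contain no pair. So there are peaks $x_k$, with $d(x_k,P_k)\le Cs_k$, which are isolated blow ups of radius comparable to $s_k$. Let $\hat u_k$ be the rescaling with center $x_k$ and scale $s_k$.

By a diagonal argument we may assume that there is a set $\Sigma\subset\Hn$, containing $0$, such that each point of $\Sigma$ is a limit of such peaks and $\hat u_k$ is locally bounded outside $\Sigma$. Peaks with different limits form pairs, so the points of $\Sigma$ are at mutual distance at least $1/2$.

By Proposition \ref{main}(b) and (\ref{harnack}), there are $\lambda_k\to\infty$ such that $\lambda_k\hat u_k\to h$ locally in $\Hn\setminus\Sigma$, where
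\[
h>0,\qquad L_0h=0,\qquad h=\Gamma+b\ \mbox{ near }0,\qquad b(0)\le0 .
\]
The function $h-\Gamma$ is bounded below near each point of $\Sigma$, and its lower limit at infinity is nonnegative. We add small multiples of the fundamental solutions with poles in $\Sigma$ and apply the maximum principle on large balls. This gives $h\ge\Gamma$. Since $b(0)\le0$, the strong maximum principle yields $h\equiv\Gamma$.

On the other hand, $\hat u_k\to0$ outside $\Sigma$, while $\hat u_k\ge c>0$ at the two points of the pair $(P_k,P_k')$. Their limits therefore lie in $\Sigma$, and one of them, say $P$, is not $0$. We apply Proposition \ref{main}(b) to the peaks converging to $P$. It shows that $\sup h/\inf h$ is infinite on every punctured neighborhood of $P$. This contradicts $h\equiv\Gamma$. $\Box$

\subsection{Completion of the proof of Theorem \ref{thm1}}

The following proposition is proved in Appendix B. Its proof uses Proposition \ref{main} and Lemma \ref{cluster}, on $\Hn$ only.

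\begin{prop}\label{entire}
Let $u$ be a positive solution of $L_0u=u^p$ on $\Hn$ which has no pair of length less than $1/2$. Then $u$ is a bubble.
\end{prop}

\begin{lem}\label{nopair}
Let $u_k$ be solutions on a fixed neighborhood of $x_\infty$, with $q_k\to p$. In cases {\rm(N)} and {\rm(F)}, some fixed ball centered at $x_\infty$ contains no pair for $u_k$ when $k$ is large.
\end{lem}

\noindent{\bf Proof.} Otherwise, along a subsequence, there are pairs of lengths $s_k\to0$ which converge to $x_\infty$. Apply (\ref{pick}) with $\Lambda_k=s_k^{-1/2}$, and then Lemma \ref{cluster}. The limit contradicts Proposition \ref{entire}. $\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{thm1}.} Suppose that $u_k(P_k)\to\infty$, where $P_k\to x_\infty\in\mathcal K$ and $q_k\to q$. If $q<p$, the doubling lemma of \cite{PQS} and (\ref{harnack}) produce a positive solution of $L_0v=v^q$ on $\Hn$. Ma and Ou \cite{MO} proved that there is none for $1<q<p$. Hence $q=p$.

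By Lemma \ref{nopair}, the peak $x_k$ near $P_k$ is an isolated blow up of radius $r_k=|\log\ep_k|^{-1/8}$. For this radius,
\[
\ep_k^4\,\ell(R_k)R_k^{2n}=r_k^{2n}\,\ep_k^{4-2n}\,\ell(R_k)\to\infty ,
\]
both for $n\ge3$ and for $n=2$. This contradicts Proposition \ref{main}(c). $\Box$

\section{The proofs of Theorem \ref{thm0} and its corollaries}

\noindent{\bf Proof of Theorem \ref{thm0}.} It is enough to bound $u$ from above. Indeed, (\ref{harnack}) then bounds all derivatives and gives $\max u\le C\min u$. Testing (\ref{Y}) with the first eigenfunction shows that $\max u^{q-1}$ is at least the first eigenvalue. In case (i) the upper bound is Theorem \ref{thm1}.

In case (ii) we use the positive mass theorem of Cheng, Chiu and Yang \cite{CCY}. Let $M^{2n+1}$, $n\ge3$, be closed and spherical, with positive CR Yamabe invariant, and not CR equivalent to the sphere. Their theorem states that, in a flat chart and with the flat contact form, the suitably normalized Green function with pole at the center has the expansion
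\[
G=\Gamma+A+O(\rho),\qquad A>0 .
\]

Suppose that $\max u_k\to\infty$. As before, $q_k\to p$. By Lemma \ref{nopair}, after passing to a subsequence, there is a finite nonempty set $\Sigma$ such that $u_k$ is locally bounded outside $\Sigma$, and each point of $\Sigma$ is the limit of an isolated blow up of fixed radius.

Fix $x_\infty\in\Sigma$. We may assume that the charts at the corresponding peaks converge to a flat chart at $x_\infty$. By Proposition \ref{main}(b) and (\ref{harnack}), there are $\lambda_k\to\infty$ such that $\lambda_ku_k$ converges on $M\setminus\Sigma$ to a positive solution $h$ of $L_\theta h=0$. In the flat chart and with the flat contact form, $h=\Gamma+b$ with $b(0)\le0$.

Let $G$ be the Green function with pole $x_\infty$. Then $h-G$ is smooth at $x_\infty$ and bounded below near the other points of $\Sigma$. Adding small multiples of the Green functions at those points and using the maximum principle, we get $h\ge G$. Thus $0<A\le b(0)\le0$, a contradiction. $\Box$

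\medskip

\noindent{\bf Proof of Corollary \ref{cor1}.} The Chern tensor of a hypersurface at a point depends only on its $4$-jet. In adapted coordinates, adding a real harmonic polynomial of bidegree $(2,2)$ to the graphing function changes $S$ by a fixed nonzero multiple of the corresponding tensor \cite{CM}. So the umbilic jets form a closed submanifold of the strictly pseudoconvex jets, of codimension
\[
\binom{n+1}2^2-n^2=\frac{n^2(n-1)(n+3)}4 .
\]
This exceeds $2n+1$ when $n\ge3$. By Thom's transversality theorem, the hypersurfaces without umbilic points form an open and dense set. Now apply Theorem \ref{thm0}(i). $\Box$

\medskip

\noindent{\bf Proof of Corollary \ref{cor2}.} The operator $L_\theta^{-1}$ is compact on $C^0(M)$. By (\ref{compact}), the total degree of the positive zeros of $u-L_\theta^{-1}u_+^q$ is the same for all $q\in[q_0,p]$.

Take $q=q_0$, and consider $L_\theta u=u_+^q+t$ for $t\ge0$. Testing with the first eigenfunction shows that there is no solution for large $t$. For bounded $t$, the solutions are bounded, by rescaling and \cite{MO}. So the degree on a large ball is $0$. For $t=0$ the only zero which is not positive is $u=0$, and its index is $1$. The positive zeros thus have total degree $-1$. $\Box$

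\section{Appendix A: The curvature terms in normal coordinates}

\noindent{\bf Proof of Lemma \ref{JL}.} Fix $x$. Let $\varphi=(\psi\circ\delta_\ep)U$, where $\psi$ is a fixed cut-off function equal to $1$ near $0$, and put
\[
\mathcal A=\int\varphi L_\ep\varphi,\qquad \mathcal B=\int a_\ep\varphi^{p+1},\qquad
Y_\ep=\mathcal A\,\mathcal B^{-\frac2{p+1}} .
\]
Jerison and Lee \cite[Section 4]{JL3} proved that, for some $c(n)>0$,
\[
\frac{Y_\ep}{Y_0}=
\begin{cases}
1-c(n)|S(x)|^2\ep^4+O(\ep^5),& n\ge3,\\
1-c(2)|S(x)|^2\ep^4\log\frac1\ep+O(\ep^4),& n=2,
\end{cases}
\]
where $Y_0=I^{1/(n+1)}$ is the value for the sphere.

Let $j(s)=\int e_\ep(s\varphi)=\frac12\mathcal As^2-\frac1{p+1}\mathcal Bs^{p+1}$. Its maximum over $s>0$ is $Y_\ep^{n+1}/(2n+2)$. We also have
\[
j'(1)=\mathcal A-\mathcal B=\ep^2\beta+O(\ep^3),\qquad j''(1)=-(p-1)I+O(\ep^2).
\]
Hence
\begin{equation}\label{max}
\frac{Y_\ep^{n+1}}{2n+2}=j(1)+\frac{\ep^4\beta^2}{2(p-1)I}+O(\ep^5).
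\end{equation}

If $n\ge3$, then (\ref{taylor}) gives
\[
j(1)=\int e_0(U)+\sum_{m=2}^4\ep^m\int e^{(m)}(U)+O(\ep^5).
\]
Comparing the coefficients of $\ep^2$, $\ep^3$ and $\ep^4$ in (\ref{max}) proves the lemma, with $\gamma_n=c(n)I/2$.

If $n=2$, then at infinity $e^{(4)}(U)$ is a homogeneous function of degree $-Q$ plus $O(\rho^{-Q-2})$. So $\int\zeta_T^2e^{(4)}(U)=J\log T+O(1)$ for a constant $J$, and
\[
j(1)=\int e_0(U)+\sum_{m=2}^3\ep^m\int e^{(m)}(U)+J\ep^4\log\frac1\ep+O(\ep^4).
\]
The same comparison shows that the terms with $m=2,3$ vanish and that $J=-\gamma_2|S(x)|^2$.

In both cases the error in the lemma is uniform in $x$, because the coefficients of $e^{(2)}$ and $e^{(4)}$ are bounded. $\Box$

\section{Appendix B: Entire solutions on the Heisenberg group}

Let $u$ be a positive solution of $L_0u=u^p$, and put $f=\frac1n\log u$. We write $f_\alpha=Z_\alpha f$, $f_{\alpha\bar\beta}=\bar Z_\beta Z_\alpha f$, $f_0=\partial_tf$, and so on, and we sum over repeated indices. Set
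\begin{gather*}
g=f_\alpha f_{\bar\alpha}+e^{2f}-if_0,\qquad D_{\alpha\beta}=f_{\alpha\beta}-2f_\alpha f_\beta,\qquad
E_{\alpha\bar\beta}=f_{\alpha\bar\beta}+g\delta_{\alpha\beta},\\
D_\alpha=D_{\alpha\beta}f_{\bar\beta},\qquad E_\alpha=E_{\alpha\bar\beta}f_\beta,\qquad G_\alpha=if_{0\alpha}+gf_\alpha .
\end{gather*}
The equation says that $E_{\alpha\bar\beta}$ is trace free. The identity of Jerison and Lee \cite{JL2}, in the form used in \cite{MO}, is
\[
{\rm Re}\,\bar Z_\alpha\Big\{e^{2(n-1)f}\big[(g-if_0)D_\alpha+(g+3if_0)E_\alpha-3if_0G_\alpha\big]\Big\}=\cD,
\]
where
\begin{align*}
\cD={}&e^{2nf}\big(|D_{\alpha\beta}|^2+|E_{\alpha\bar\beta}|^2\big)\\
&+e^{2(n-1)f}\big(|G_\alpha|^2+|G_\alpha+D_\alpha|^2+|G_\alpha-E_\alpha|^2+|D_{\alpha\beta}f_{\bar\gamma}+E_{\alpha\bar\gamma}f_\beta|^2\big).
\end{align*}
Let $\cE=e^{2(n-1)f}|g|^2$. The vector field in the identity is bounded by $C\sqrt{\cD\cE}$. As in \cite{MO,CLMR,FV}, we test with the square of a cut-off function and obtain
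\begin{equation}\label{cacc}
\int_{B(0,R)}\cD\le\frac C{R^2}\int_{B(0,2R)}\cE .
\end{equation}
The quantities $\int_{B(x,r)}\cE$ and $r^2\int_{B(x,r)}\cD$ are scale invariant. Under the hypothesis of (\ref{harnack}),
\begin{equation}\label{Ebound}
\cE(x)\le Cr^{-4}u(x)^{2-\frac2n}.
\end{equation}

\begin{lem}\label{decay}
Let $u$ be a positive solution of $L_0u=u^p$ on $\Hn$. If $\cD\equiv0$, or if $u\le C\ly^{-n}$, then $u$ is a bubble.
\end{lem}

\noindent{\bf Proof.} If $u\le C\ly^{-n}$, then $\cE\le C\ly^{-Q}$ by (\ref{Ebound}), and (\ref{cacc}) gives $\cD\equiv0$.

So let $\cD\equiv0$. We conclude as in \cite{JL2}. Since $E_{\alpha\bar\beta}=0$ and $n\ge2$, $f$ is the real part of a CR function \cite{L}. Hence $e^{-2f}=|\psi|^2$ for a CR function $\psi$ without zeros. The equation $D_{\alpha\beta}=0$ becomes $Z_\alpha Z_\beta\psi=0$. Applying $\bar Z_\alpha$ to $Z_\alpha Z_\alpha\psi=0$, with no summation, gives $Z_\alpha\partial_t\psi=0$. So $\partial_t\psi$ is constant, and $\psi$ is an affine function of $(z,\omega)$.

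Since $\psi$ is not constant and has no zeros, after a left translation $\psi=c(\omega+i\lambda)$ with $\lambda>0$. The equation determines $|c|$, and $u=|\psi|^{-n}$ is a bubble. $\Box$

\begin{lem}\label{gap}
There are constants $C_2,c_2>0$, depending only on $n$, such that every positive solution of $L_0u=u^p$ on $\Hn$ has the following properties.

{\rm(i)} If $B(x,r)$ contains no pair, then $\int_{B(x,r/4)}\cE\le C_2$.

{\rm(ii)} If $(P,P')$ is a pair of length $s$, then $\int_{B(P,C_2s)}\cD\ge c_2s^{-2}$.
\end{lem}

\noindent{\bf Proof.} (i) Suppose that the integrals tend to infinity along a sequence $u_k$, normalized so that $x=0$ and $r=1$. By (\ref{Ebound}), $u_k$ is unbounded on $B(0,\frac12)$. Let $x_k$ maximize $u_k$ on $\bar B(0,\frac34)$. The inequality (\ref{peak}) holds on this ball, so ${\rm dist}(x_k,B(0,\frac12))\to0$ along a subsequence, and $x_k$ is an isolated blow up of a fixed radius.

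Write $d_k=d(x_k,\cdot)$. By Proposition \ref{main}(a), together with (\ref{peak}) away from $x_k$, and by (\ref{Ebound}),
\[
\cE\le C+C\ep_k^{2n-2}(\ep_k+d_k)^{-4n}\qquad\mbox{on }B(0,\tfrac14).
\]
Since $4n>Q$, the integral of the right side is bounded. This is a contradiction.

(ii) Otherwise there are solutions $u_k$ and pairs of lengths $s_k$ with $s_k^2\int_{B(P_k,2ks_k)}\cD\to0$. By (\ref{pick}) with $\Lambda=k$, we find new pairs such that
\[
\hat s_k^2\int_{B(\hat P_k,k\hat s_k)}\cD\to0,
\]
and such that $B(\hat P_k,k\hat s_k)$ contains no pair of length less than $\hat s_k/2$. After a translation and a dilation, $\hat P_k=0$ and $\hat s_k\to0$. Lemma \ref{cluster} then produces an entire solution which has $\cD\equiv0$ and is not a bubble. This contradicts Lemma \ref{decay}. $\Box$

\medskip

\noindent{\bf Proof of Proposition \ref{entire}.} If $u$ has no pair at all, then $d(0,y)\le K\ep_u(y)$ for $y$ large. So $u\le C\ly^{-n}$, and Lemma \ref{decay} applies. Otherwise, let
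\[
\sigma(x)=\sup\{r:\ B(x,r)\mbox{ contains no pair}\},\qquad \mathcal N(R)=\int_{B(0,R)}\sigma^{-Q}.
\]
The function $\sigma$ is finite and $1$-Lipschitz, and $\sigma\ge\frac14$ by hypothesis. In particular $\mathcal N(R)\le CR^Q$. Let $R\ge\sigma(0)$.

If $y\in B(0,R)$ and $x\in B(y,\sigma(y)/5)$, then $x\in B(0,2R)$ and $y\in B(x,\sigma(x)/4)$. Moreover $\int_{B(y,\sigma(y)/5)}\sigma^{-Q}\ge c(n)$. By Fubini's theorem and Lemma \ref{gap}(i),
\[
\int_{B(0,R)}\cE\le C\int_{B(0,2R)}\sigma(x)^{-Q}\Big(\int_{B(x,\sigma(x)/4)}\cE\Big)dx\le C\mathcal N(2R).
\]
Combining this with (\ref{cacc}), we get
\begin{equation}\label{DN}
\int_{B(0,2R)}\cD\le CR^{-2}\mathcal N(8R).
\end{equation}

Conversely, $B(x,2\sigma(x))$ contains a pair, whose length is at most $4\sigma(x)$. With $C_3=2+4C_2$, Lemma \ref{gap}(ii) gives
\[
\int_{B(x,C_3\sigma(x))}\cD\ge c\,\sigma(x)^{-2}.
\]
Let $0<\eta<1/C_3$. By Fubini's theorem again,
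\begin{align*}
\int_{B(0,R)\cap\{\sigma\le\eta R\}}\sigma^{-Q}
&\le C\int_{B(0,R)\cap\{\sigma\le\eta R\}}\sigma(x)^{2-Q}\int_{B(x,C_3\sigma(x))}\cD(y)\,dy\,dx\\
&\le C\int_{B(0,2R)}\cD(y)\int_{B(y,C_3\eta R)}d(x,y)^{2-Q}\,dx\,dy
\ \le\ C\eta^2R^2\int_{B(0,2R)}\cD .
\end{align*}
The set $\{\sigma>\eta R\}$ contributes at most $C\eta^{-Q}$ to $\mathcal N(R)$. Together with (\ref{DN}), this yields
\[
\mathcal N(R)\le C\eta^2\mathcal N(8R)+C\eta^{-Q}.
\]
Choose $\eta$ so that $C\eta^2\le8^{-Q-1}$, and iterate. Since $\mathcal N(R)\le CR^Q$, we conclude that $\mathcal N$ is bounded. Then (\ref{DN}) gives $\cD\equiv0$, and $u$ is a bubble by Lemma \ref{decay}. $\Box$

\end{document}
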